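\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\En}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{An adaptive multiscale solver for high-contrast $p$-norm flow problems\\ in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we show that $p$-norm flow problems and $p$-Laplace equations on an arbitrary weighted graph with $m$ edges can be solved to high accuracy in nearly linear time. For every $1<p<\infty$, the running time is $m$ times a fixed polynomial in $p$, $1/(p-1)$ and $\log(mW/\varepsilon)$, where $W$ bounds the data and $\varepsilon$ is the error. For $p\ne2$, the best earlier bound known to us is $m^{1+o(1)}$. The method consists of (1) an a-posteriori estimate of the energy error, (2) local residual indicators, and (3) corrections wherever an indicator exceeds a threshold. Each correction lowers an energy by an amount that pays for its cost. Flow problems use an indicator based on cuts. Voltage problems use an indicator based on new multiscale basis functions. These functions give, for every weighted graph Laplacian, a factored approximate inverse with polylogarithmically many entries per row and polylogarithmic condition number.
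\end{abstract}

\section{Introduction}

Many flows in heterogeneous media and networks obey a nonlinear relation between flux and pressure drop. Examples are Darcy--Forchheimer flow, gas and water networks, and the $p$-Laplace equation. On a graph, these models minimize a weighted sum of $p$-th powers over flows or over voltages. When $p=2$, the problem is a Laplacian linear system. It can be solved in nearly linear time, that is, in time $m\log^{O(1)}m$ for a graph with $m$ edges (e.g., \cite{ST14,KOSZ,KLPSS,JS}). It is natural to ask whether the same is true for $p\neq2$.

In this paper, we answer this question affirmatively for every $1<p<\infty$, for both flows and voltages, and for arbitrary graphs. The cost depends only polylogarithmically on the contrast of the weights and on the accuracy. For $p\ge2$, the energy may also contain arbitrary linear and quadratic terms, and the dependence on $p$ is polynomial.

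In earlier work, the problem was reduced to about $m^{|1/2-1/p|}$ linear systems \cite{BCLL}. Iterative refinement \cite{AKPS} lowered this number to about $m^{|p-2|/(2p+|p-2|)}$. Almost-linear time $m^{1+o(1)}$ was reached for unit weights and large $p$ in \cite{KPSW}, and for weighted problems on slightly dense graphs in \cite{ABKS}. The general almost-linear bound is due to Chen, Kyng, Liu, Peng, Probst Gutenberg and Sachdeva \cite{CKLPPS}; see also \cite{BCKLMPS}. These last two algorithms maintain recursive data structures under changing weights. Their overhead has the form $\exp(\log^{c}m)$ with $c>0$, which exceeds every power of $\log m$. Nearly linear bounds are known for approximate maximum flow \cite{Peng}, with polynomial dependence on $1/\varepsilon$, and for quadratic problems with sign constraints \cite{CPW}. We are not aware of a nearly linear high-accuracy algorithm on general graphs for any fixed $p\ne2$.

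Our starting point is the adaptive method of Chung, Efendiev and Li \cite{CEL} for linear high-contrast problems. They bound the error by local residuals, measured in coefficient-dependent dual norms and weighted by inverse local eigenvalues. Work is then spent only where these indicators are large, and a contraction follows. We use the same principle to bound the running time of a nonlinear solver. A global linear solve makes a residual small on average, but it can leave peaks that dominate a $p$-th power. We instead mark local indicators one at a time, until the residual is small on \emph{every} edge. The cost of each correction is charged to the energy it removes. The weights that define the indicators stay fixed during this process, so no recursive dynamic data structure is needed.

We use two kinds of indicators. For flows, the residual is tested against a known family of cuts. For voltages, we need test functions that measure the dual energy norm and have small overlap. We construct them from layers of local Green's functions, in which a diffusion time takes the place of the inverse eigenvalue of \cite{CEL}. To our knowledge, the resulting sparse approximate inverse (Theorem~\ref{thm:basis}) is also new.

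Several ingredients come from elsewhere. The outer iteration is the iterative refinement of \cite{AKPS}, and related error measures appear in the adaptive method of \cite{DK}. Corrections along cuts were studied in \cite{HJPW}. They were combined with tree cut sparsifiers in \cite{BCKLMPS}, and charging updates to total movement is used there and in \cite{CKLPPS}. Our basis is modeled on multilevel preconditioners \cite{BPX} and diffusion wavelets \cite{CM}. Starting diffusions at random vertices is familiar from local graph partitioning \cite{ST13,ACL}. We locate their supports by group testing \cite{CoMu}, and we reconcile local copies of a coefficient by pairwise averaging \cite{BGPS}.

Section~\ref{sec:prelim} states the problem and the results that we quote. The basis functions are built in Section~\ref{sec:basis}. Section~\ref{sec:adapt} describes the indicators and the algorithm, and states the main theorem. Other exponents and examples are treated in Section~\ref{sec:examples}. All proofs are collected in Section~\ref{sec:analysis}, and conclusions follow.

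\section{Preliminaries}
\label{sec:prelim}

Let $(V,E)$ be a connected graph with $n$ vertices and $m$ edges. Parallel edges are allowed, and there are no loops. We orient the edges and write $(Bx)_e=x_u-x_v$ for $e=(u,v)$. The space $\ker B^T$ of circulations and the space $\operatorname{range}B$ of gradients are orthogonal complements in $\mathbb R^E$. Let $U$ be either one of them. For $p\ge2$, we consider
\begin{equation}\label{eq:problem}
\En_{\min}=\min_{z\in z^0+U}\En(z),\qquad
\En(z)=\sum_{e\in E}\Big(g_ez_e+\frac{r_e}{2}z_e^2+\frac{\kappa_e}{p}|z_e|^p\Big).
\end{equation}
We call \eqref{eq:problem} a \emph{flow problem} if $U=\ker B^T$ and a \emph{voltage problem} if $U=\operatorname{range}B$. For some $W\ge2$, we assume that
\[
|g_e|\le W,\qquad |z^0_e|\le W,\qquad 0\le r_e\le W,\qquad W^{-1}\le\kappa_e\le W .
\]
The tolerance is $0<\varepsilon<1/2$, and we set $\ell=p\log(mW/\varepsilon)$.

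We count exact operations on real numbers, including powers. The constants in $O(\cdot)$ are absolute. ``With high probability'' means with failure probability at most $e^{-A\ell}$, for a constant $A$ that we may choose. Unmarked vector norms are Euclidean.

We will use auxiliary weights $c_e>0$ with $c_{\max}/c_{\min}\le e^{O(\ell)}$. For such weights, let
\[
C=\operatorname{diag}(c)B,\qquad L=C^TC,\qquad \|x\|_L=\|Cx\|.
\]
A vector $b\in\mathbb R^V$ with zero sum is called a \emph{demand}. Its dual norm satisfies
\[
\|b\|_*^2=b^TL^+b=\min\{\|f\|^2:\ C^Tf=b\}.
\]
We quote three results.

\begin{enumerate}
\item[(P1)] \emph{Linear solvers} \cite{ST14,KOSZ}. A positive definite, symmetric, diagonally dominant system with $m'\le O(m)$ nonzero entries can be solved to relative energy error $e^{-O(\ell)}$ in time $m'\ell^{O(1)}$. In time $m\ell^{O(1)}$, one can also find for a demand $b$ a vector $f$ with $C^Tf=b$ exactly and $\|f\|^2\le2\|b\|_*^2$.

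\item[(P2)] \emph{Congestion approximators} \cite{RST,Peng,LRW,Sherman}. In time $m\ell^{O(1)}$, one can compute a family $\mathcal S$ of proper nonempty vertex sets and a number $2\le K\le\ell^{O(1)}$ with the following properties. Each vertex lies in at most $K/2$ sets. If a demand $b$ satisfies $|\sum_{u\in S}b_u|\le\lambda\sum_{e\in\partial S}c_e$ for all $S\in\mathcal S$, then a vector $f$ with $C^Tf=b$ and $\|f\|_\infty\le K\lambda$ can be computed in time $m\ell^{O(1)}$.

\item[(P3)] \emph{Matrix Chernoff bound} \cite{Tropp}. Let $Y$ be a sum of independent positive semidefinite matrices of order at most $n$ and norm at most one. If $\mathbb EY\succeq\mu I$, then $Y\succeq\frac\mu2I$ with probability at least $1-ne^{-\mu/8}$.
\end{enumerate}
The algorithms in (P1) and (P2) are randomized. They succeed with high probability after $O(\ell)$ repetitions, if we keep the best solution or the union of the families.

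\section{Multiscale basis functions for high-contrast networks}
\label{sec:basis}

In this section, we construct test functions for the norm $\|\cdot\|_*$. By scaling, we may assume that $c_{\max}=1$.

\subsection{Local basis functions}

Let $d_u$ be the number of edges at $u$, and let $D=\operatorname{diag}(d_u)$. Let $\mathcal T$ be the set of powers of two in $[1/2,\,4mn/c_{\min}^2]$. For $s\in V$ and $t\in\mathcal T$, we define the Green's function $G_{s,t}$ by
\begin{equation}\label{eq:green}
(tL+D)\,G_{s,t}=\mathbf 1_s .
\end{equation}
The matrix $tL+D$ is a symmetric M-matrix with row sums $d_u$. Hence
\begin{equation}\label{eq:mass}
G_{s,t}(u)=G_{u,t}(s)\ge0,\qquad \sum_{s}d_sG_{s,t}(u)=1,\qquad G_{s,t}(u)\le 1/d_s .
\end{equation}

Next, we cut $G_{s,t}$ into layers. Let $\chi$ be the $C^1$ function with $\chi(0)=0$ whose derivative is $1$ on $(-\infty,1]$, $2-a$ at $a\in[1,2]$, and $0$ on $[2,\infty)$. Let $J$ be the smallest integer with $2^J\ge54m|\mathcal T|$. We set
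\[
\chi_j(a)=2^{-j}\chi(2^ja),\qquad F_j=\chi_j-\chi_{j+1}\quad(0\le j<J).
\]
The function $F_j$ vanishes for $a\le2^{-j-1}$, is constant for $a\ge2^{1-j}$, and is at most $2^{-j}$. Its derivative takes values in $[0,1]$ and is $2^{j+1}$-Lipschitz. Since $G_{s,t}\le1$, we have
\begin{equation}\label{eq:layers}
G_{s,t}=\sum_{j<J}F_j(G_{s,t})+\chi_J(G_{s,t}).
\end{equation}
The ideal basis functions are $\psi_{s,t,j}=(t2^j)^{1/2}F_j(G_{s,t})$.

\subsection{Sampling and localization}

The support of $\psi_{s,t,j}$ meets $O(2^j)$ edges. We therefore keep about a fraction $2^{-j}$ of these functions, and we compute each of them from a local problem. For a large constant $A_0$, let
\[
N=\lceil A_0J\ell\rceil,\qquad K=8NJ|\mathcal T|,\qquad \zeta=\frac1{25K}.
\]
Note that $J,|\mathcal T|=O(\ell)$, so $K=O(\ell^4)$. For each pair $(t,j)$, we proceed as follows.

\begin{enumerate}
\item[Step 1:] Sample the sources. For each $s$ with $d_s\le2^{j+1}$, make $N$ independent trials, each of which selects $s$ with probability $d_s2^{-j-1}$. Let $I_{t,j}$ be the resulting multiset.

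\item[Step 2:] Find the local regions $\omega_s$, which are initially empty. Label the vertices by binary strings of length $\lceil\log_2n\rceil$, and repeat the following $O(\ell)$ times. Put each distinct $s\in I_{t,j}$ into one of $\lceil8N/\zeta\rceil$ buckets, independently and uniformly. For each bucket, bit position and bit value, compute the sum of $G_{s,t}$ over the members whose label has that bit value. This is one linear solve, which we perform to accuracy $\zeta2^{-j}/8$ in the maximum norm. Each vertex $u$ now reads one label from each bucket, by choosing at every position the bit value with the larger sum at $u$. If this is the label of some $s\in I_{t,j}$, add $u$ to $\omega_s$.

\item[Step 3:] Solve the local problems. For $s\in I_{t,j}$, solve \eqref{eq:green} on $\omega_s$ with zero values outside $\omega_s$, to error $\zeta2^{-j}$ in the norm of $tL+D$. Call the result $\widetilde G$, and set $\widetilde\psi_{s,t,j}=(t2^j)^{1/2}F_j(\widetilde G)$.
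\end{enumerate}
We discard the constant functions among the $\widetilde\psi_{s,t,j}$, and we normalize the others to obtain functions $\phi_i$ with $\|\phi_i\|_L=1$.

\begin{theorem}\label{thm:basis}
The functions $\phi_i$ are computed in time $m\ell^{O(1)}$. With high probability, each edge meets the support of at most $K=O(\ell^4)$ of them, and every demand $b$ satisfies
\begin{equation}\label{eq:frame}
\|b\|_*^2\le\sum_i\ip{b}{\phi_i}^2\le K\|b\|_*^2 .
\end{equation}
\end{theorem}

In matrix form, $\Phi=[\phi_i]$ has at most $K$ nonzero entries per row, and $L^+\preceq\Phi\Phi^T\preceq KL^+$ as forms on demands. Thus the local residuals $\ip b{\phi_i}$ give a reliable and efficient error estimator on any weighted graph.

\section{A-posteriori error estimate and adaptive correction}
\label{sec:adapt}

In this section, we first bound the error of an approximate solution $z\in z^0+U$. We then introduce the indicators and the algorithm. Let $R=-\nabla\En(z)$ be the residual, and define
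\[
\rho_e=r_e+\kappa_e|z_e|^{p-2},\qquad
\gamma_e(s)=\int_0^{|s|}\max\{\rho_e\tau,\ \kappa_e\tau^{p-1}\}\,d\tau,
\]
with the convention $0^0=1$. For a vector $\delta$, we write $\gamma(\delta)=\sum_e\gamma_e(\delta_e)$, and likewise for other separable functions. A superscript star denotes the convex conjugate. All these scalar functions have closed forms.

\begin{theorem}\label{thm:post}
For all $q\in R+U^\perp$ and $\delta\in U$,
\begin{align}
\En(z)-\En_{\min}&\le4\gamma^*(q),\label{eq:reliable}\\
\En(z)-\En\Big(z+\frac{\delta}{9p^2}\Big)&\ge\frac{\ip R\delta-\gamma(\delta)}{9p^2}.\label{eq:descent}
\end{align}
\end{theorem}

Given $q$ with $\nu=\gamma^*(q)>0$, our aim is either to reduce the estimator $\nu$, or to find $\delta$ with $\ip R\delta-\gamma(\delta)\ge\nu/16$. We choose a unit $\sigma_e$ on each edge so that a change of one unit costs about an equal share $\theta$ of $\nu$:
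\begin{equation}\label{eq:scale}
\theta=\frac\nu m,\qquad
\sigma_e=\min\Big\{\Big(\frac\theta{\rho_e}\Big)^{1/2},\Big(\frac\theta{\kappa_e}\Big)^{1/p}\Big\},\qquad
\mu_e=\frac{\kappa_e\sigma_e^p}{\theta}\le1 .
\end{equation}
The first entry of the minimum is infinite if $\rho_e=0$. With $\Sigma=\operatorname{diag}(\sigma)$, we set
\begin{equation}\label{eq:kh}
k_e(s)=\int_0^{|s|}\max\{\tau,\mu_e\tau^{p-1}\}\,d\tau,\qquad h_e=k_e^*,\qquad
y^0=\theta^{-1}\Sigma q,\qquad X=\Sigma^{-1}U .
\end{equation}
The function $k_e$ is $1$-strongly convex and equals $s^2/2$ on $[-1,1]$. Hence $h_e\ge0$, and $h_e'$ is $1$-Lipschitz.

For a flow problem, we take $c_e=\sigma_e$, so that $X=\ker C^T$. For a voltage problem, we take $c_e=1/\sigma_e$, so that $X=\operatorname{range}C$. Let $\alpha=1/48$. Each of the two procedures below starts from $y=y^0$ and returns vectors $y$, $y'$ and $w$.

\medskip
\noindent{\bf Cut-based indicator} (flow problems):

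Take $\mathcal S$ and $K$ from (P2), and let $\lambda=\alpha/K$ and $a_S=C\mathbf 1_S$. We store coefficients $\xi_S$ and a delayed copy $\xi_{Se}$ for each $e\in\partial S$. All of them are initially zero. They represent the vectors
\[
y=y^0+\sum_S\xi_Sa_S,\qquad \bar y_e=y^0_e+\sum_S\xi_{Se}a_{Se},
\]
of which only $\bar y$ is kept explicitly. The indicator is
\[
\eta_S=\ip{a_S}{\nabla h(\bar y)}/\|a_S\|_1 .
\]
While some $|\eta_S|>3\lambda/4$, we subtract $\operatorname{sign}(\eta_S)\lambda/(2\|a_S\|_\infty)$ from $\xi_S$. After this correction, we refresh $\xi_{Se}:=\xi_S$ for all $e$ with $|a_{Se}||\xi_{Se}-\xi_S|>\lambda/(4K)$.

At the end, we use (P2) to find $f$ with $C^Tf=C^T\nabla h(y)$. We return $y$, $y'=y$ and $w=\nabla h(y)-f$.

\medskip
\noindent{\bf Basis-based indicator} (voltage problems):

Take $\phi_i$ and $K$ from Theorem~\ref{thm:basis}, and let $\beta=4K/\alpha^2$ and $a_i=C\phi_i$. For each $i$, choose an edge $e_i$ that maximizes $|a_{ie}|$. We store $y$ and a number $\xi_{ie}$, initially zero, for each pair with $a_{ie}\ne0$. The indicators are
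\[
\eta_e=h_e'(y_e)+\beta\sum_ia_{ie}\xi_{ie},\qquad
\eta_{ie}=\beta K\,|a_{ie}|\,|\xi_{ie}-\xi_{ie_i}| .
\]
We apply the following two corrections, in any order, as long as possible.
\begin{itemize}
\item If $|\eta_e|>\alpha/2$, let $s=-\eta_e/(1+\beta K)$. Add $s$ to $y_e$, and add $s/a_{ie}$ to every stored $\xi_{ie}$ of this edge.
\item If $\eta_{ie}>\alpha/2$, replace both $\xi_{ie}$ and $\xi_{ie_i}$ by their mean with weights $a_{ie}^2$ and $a_{ie_i}^2$.
\end{itemize}

At the end, we use (P1) to find $f$ with $C^Tf=C^T(y-y^0)$. We return $y$, $y'=y-f$ and $w=-\beta\sum_i\xi_{ie_i}a_i$.

\medskip
\noindent{\bf Adaptive algorithm}: Start with $z=z^0$ and $q=R$, and repeat the following steps.
\begin{enumerate}
\item[Step 1:] Estimate the error. Compute $\nu=\gamma^*(q)$. If $4\nu\le\varepsilon$, return $z$.
\item[Step 2:] Build the test functions. Form \eqref{eq:scale} and \eqref{eq:kh}, and compute the cuts or the basis functions for the weights $c$.
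\item[Step 3:] Mark and correct. Run the appropriate procedure above to obtain $y$, $y'$ and $w$.
\item[Step 4:] Update. If $h(y')\le m/4$, replace $q$ by $\theta\Sigma^{-1}y'$. Otherwise, replace $z$ by $z+\Sigma w/(18p^2)$, recompute $R$ and $\gamma$, and set $q=R$.
\end{enumerate}

We can now state the main result.

\begin{theorem}\label{thm:conv}
Let $p\ge2$, and let \eqref{eq:problem} be a flow problem or a voltage problem. With high probability, the following holds. Each update of $q$ alone multiplies $\nu$ by at most $3/4$. Each update of $z$ satisfies
\begin{equation}\label{eq:contract}
\En(z_{\rm new})-\En_{\min}\le\Big(1-\frac1{576p^2}\Big)\big(\En(z)-\En_{\min}\big).
\end{equation}
The algorithm returns $z\in z^0+U$ with $\En(z)\le\En_{\min}+\varepsilon$ in time
\[
m\,\big(p\log(mW/\varepsilon)\big)^{O(1)} .
\]
\end{theorem}

We remark that the exponent in this bound does not depend on $p$. The final vector $q$ certifies the accuracy through \eqref{eq:reliable}.

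\section{Other exponents and examples}
\label{sec:examples}

Duality exchanges flows with voltages, and $p$ with $p'=p/(p-1)$. Since Theorem~\ref{thm:conv} covers both subspaces, it also gives the remaining exponents.

\begin{corollary}\label{cor:small}
Let $1<p<2$ and $r=0$ in \eqref{eq:problem}. For both flow and voltage problems, a vector $z\in z^0+U$ with $\En(z)\le\En_{\min}+\varepsilon$ can be computed with high probability in time $m\,(p'\log(mW/\varepsilon))^{O(1)}$.
\end{corollary}

Below, $b$ is a demand with $\|b\|_\infty=1$, and $f^b$ is the flow on a spanning tree with $B^Tf^b=b$. Its entries are at most $n$.
\begin{itemize}
\item {\bf Minimum $p$-norm flow.} To minimize $\sum_e\kappa_e|f_e|^p$ subject to $B^Tf=b$, take $z^0=f^b$ and $g=r=0$. The minimum is at least $W^{-1}m^{-p}$. Hence relative error $\varepsilon$ is obtained within a bound of the same form.
\item {\bf The $p$-Laplace equation.} To minimize $\frac1p\sum_e\kappa_e|(Bx)_e|^p-\ip bx$, take $z^0=r=0$ and $g=-f^b$. Prescribed values $x^0$ on a vertex set are handled by taking $z^0=Bx^0$, identifying these vertices and dropping the loops.
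\item {\bf Darcy--Forchheimer flow.} The law $(Bx)_e=r_ef_e+\kappa_e|f_e|f_e$, together with $B^Tf=b$, is the optimality condition of the flow problem with $p=3$ and $g=0$.
\end{itemize}

\section{Convergence analysis}
\label{sec:analysis}

This section contains the proofs of the results stated above. We will use two elementary estimates. First, suppose that $\|x_i\|_L\le a$ for all $i$, and that each edge meets the support of at most $K$ of the $x_i$. Write $b=C^Tf$ with $\|f\|=\|b\|_*$. The Cauchy--Schwarz inequality on the support of each $Cx_i$ gives
\begin{equation}\label{eq:overlap}
\sum_i\ip b{x_i}^2=\sum_i\ip f{Cx_i}^2\le Ka^2\|b\|_*^2 .
\end{equation}
Second, let $F$ be nondecreasing and $1$-Lipschitz with $F(0)=0$, and let $G=G_{s,t}$. Comparing edge by edge and using \eqref{eq:green}, we have
\begin{equation}\label{eq:energy}
t\|F(G)\|_L^2\le t\,F(G)^TLG=F(G)^T(\mathbf 1_s-DG)\le\sup F .
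\end{equation}
In particular, $\|\psi_{s,t,j}\|_L\le1$.

\subsection{Proof of Theorem \ref{thm:basis}}

\emph{The ideal functions.} Consider the eigenproblem $Lx=\lambda Dx$. If $\sum_ud_ux_u=0$, then
\[
\|x\|_\infty\le\max x-\min x\le\sqrt n\,\|x\|_L/c_{\min}.
\]
Also $L\preceq2D$. The nonzero eigenvalues therefore lie in $[c_{\min}^2/(2mn),\,2]$. For each of them, some $t\in\mathcal T$ satisfies $1\le t\lambda\le2$, and then $t/(1+t\lambda)^2\ge2/(9\lambda)$.

Let $b_\lambda$ be the inner products of $b$ with a $D$-orthonormal eigenbasis. Then
\[
\|b\|_*^2=\sum_{\lambda>0}\frac{b_\lambda^2}{\lambda}
\le\frac92\sum_{t}\sum_{\lambda>0}\frac{t\,b_\lambda^2}{(1+t\lambda)^2}
=\frac92\sum_{t}\sum_s t\,d_s\ip b{G_{s,t}}^2 .
\]
We insert \eqref{eq:layers}. By \eqref{eq:energy}, $t\ip b{\chi_J(G_{s,t})}^2\le\frac32 2^{-J}\|b\|_*^2$. Since $\sum_sd_s=2m$, it follows that
\[
\|b\|_*^2\le9J\sum_{s,t,j}d_s2^{-j}\ip b{\psi_{s,t,j}}^2+27m|\mathcal T|2^{-J}\|b\|_*^2 .
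\]
The last term is at most $\frac12\|b\|_*^2$. Thus
\begin{equation}\label{eq:ideal}
\|b\|_*^2\le18J\sum_{s,t,j}d_s2^{-j}\ip b{\psi_{s,t,j}}^2 .
\end{equation}

\emph{The sample.} By \eqref{eq:mass}, $\psi_{s,t,j}=0$ if $d_s>2^{j+1}$, so Step 1 omits no nonzero term. Each trial contributes a quadratic form in $b$ that is at most $\|b\|_*^2$. By \eqref{eq:ideal}, the expected sum of these forms is at least $N\|b\|_*^2/(36J)$. For $A_0$ large, (P3) shows that, with high probability,
\begin{equation}\label{eq:sample}
\sum_{t,j}\sum_{s\in I_{t,j}}\ip b{\psi_{s,t,j}}^2\ge9\|b\|_*^2\qquad\text{for all demands } b .
\end{equation}
We also have, with high probability,
\begin{equation}\label{eq:load}
\sum_{s\in I_{t,j}}\min\{1,\,2^jG_{s,t}(u)\}\le N\qquad\text{for all } t,j,u .
\end{equation}
Indeed, the left side is a sum of independent variables in $[0,1]$, and its mean is at most $N/2$ by \eqref{eq:mass}. It thus exceeds $N$ with probability at most $e^{-N/6}$.

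By \eqref{eq:load}, each vertex lies in at most $4N$ of the sets
\[
\Omega_{s,t,j}=\{u:\ G_{s,t}(u)>2^{-j-2}\},\qquad s\in I_{t,j}.
\]
Summing over $t$, $j$ and the two endpoints, each edge meets at most $K$ of these sets.

\emph{The local regions.} Fix the sample, and suppose that $s\in I_{t,j}$ and $G_{s,t}(u)>\zeta2^{-j}$. In one repetition of Step 2, the other members of the bucket of $s$ contribute at most $\zeta/8$ in expectation to the sum in \eqref{eq:load}. With probability at least $3/4$, they contribute at most $\zeta/2$. In that case none of their terms is truncated, and their Green's functions sum to at most $\zeta2^{-j}/2$ at $u$. At every bit position, the sum containing $s$ then exceeds the other sum by more than $\zeta2^{-j}/2$. The computed sums are accurate enough for $u$ to read the label of $s$. After $O(\ell)$ repetitions, with high probability,
\begin{equation}\label{eq:outside}
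G_{s,t}\le\zeta2^{-j}\ \text{ outside }\omega_s,\qquad\text{for all } t,\ j \text{ and } s\in I_{t,j}.
\end{equation}

\emph{The localization error.} Write $G=G_{s,t}$, and let $G^\omega$ be the exact local solution in Step 3. The difference $G-G^\omega$ solves the homogeneous equation on $\omega_s$. By \eqref{eq:outside} and the maximum principle, $0\le G-G^\omega\le\zeta2^{-j}$. By Galerkin orthogonality,
\[
\|G-G^\omega\|_{tL+D}^2=(G-G^\omega)^T(tL+D)G=(G-G^\omega)(s)\le\zeta2^{-j}.
\]
The norm of $tL+D$ dominates the maximum norm. Hence $Z=G-\widetilde G$ satisfies
\[
\|Z\|_\infty\le2\zeta2^{-j},\qquad t^{1/2}\|Z\|_L\le2(\zeta2^{-j})^{1/2}.
\]
Since $\zeta\le1/8$, both $\psi_{s,t,j}$ and $\widetilde\psi_{s,t,j}$ vanish outside $\Omega_{s,t,j}$.

Consider the function $H(a,\tau)=F_j(a)-F_j(a-\tau)$ for $|\tau|\le2\zeta2^{-j}$. We have $|\partial_\tau H|\le1$ and $|\partial_aH|\le4\zeta$, and $\partial_aH=0$ for $a\ge3\cdot2^{-j}$. Therefore, on every edge,
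\[
|(BH(G,Z))_e|\le|(BZ)_e|+4\zeta\,\big|(B\min\{G,3\cdot2^{-j}\})_e\big| .
\]
Applying \eqref{eq:energy} to the last term, we obtain
\[
\|\psi_{s,t,j}-\widetilde\psi_{s,t,j}\|_L\le2\sqrt\zeta+4\sqrt3\,\zeta\le5\sqrt\zeta=K^{-1/2}.
\]
By \eqref{eq:overlap}, the sum of $\ip b{\psi_{s,t,j}-\widetilde\psi_{s,t,j}}^2$ over the sample is at most $\|b\|_*^2$. The triangle inequality and \eqref{eq:sample} give $\sum\ip b{\widetilde\psi_{s,t,j}}^2\ge4\|b\|_*^2$. Since $\|\widetilde\psi_{s,t,j}\|_L\le2$, the lower bound in \eqref{eq:frame} follows. The upper bound is \eqref{eq:overlap}.

\emph{The cost.} Step 1 makes $n\ell^{O(1)}$ trials. Step 2 makes $\ell^{O(1)}$ global solves. Their solutions have norm at most $\sqrt n$ in the norm of $tL+D$, so relative accuracy $e^{-O(\ell)}$ suffices. Each vertex joins at most one region per bucket and repetition. The local problems of Step 3 therefore have total size $m\ell^{O(1)}$, and their solutions have norm at most one. An application of (P1) completes the proof. \qed

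\subsection{Proof of Theorem \ref{thm:post}}

We write
\[
\En(z+\delta)=\En(z)-\ip R\delta+\sum_e\mathcal B_e(\delta_e),
\]
where $\mathcal B_e(0)=0$ and
\[
\mathcal B_e'(s)=r_es+\kappa_e\big(|z_e+s|^{p-2}(z_e+s)-|z_e|^{p-2}z_e\big).
\]
We first prove the following form of the refinement inequality of \cite{AKPS}:
\begin{equation}\label{eq:bregman}
\gamma_e(s/2)\le\mathcal B_e(s)\le\gamma_e(3ps).
\end{equation}
Since $\mathcal B_e'(s)$ has the sign of $s$, it suffices to compare derivatives. We omit the index $e$.

For real $a$ and $b$, we have
\[
(|a|^{p-2}a-|b|^{p-2}b)(a-b)=\tfrac12(|a|^{p-2}+|b|^{p-2})(a-b)^2+\tfrac12(|a|^{p-2}-|b|^{p-2})(a^2-b^2),
\]
and the last term is nonnegative. As $\max\{|z|,|z+s|\}\ge|s|/2$, this gives
\[
|\mathcal B'(s)|\ge r|s|+\tfrac12\kappa|s|\max\{|z|,|s|/2\}^{p-2}
\ge\max\{\rho|s|/4,\ 2^{-p}\kappa|s|^{p-1}\}.
\]
This proves the lower bound.

For the upper bound, we distinguish the cases $|s|\le|z|/p$ and $|s|>|z|/p$ to get
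\[
|z+s|^{p-2}\le3|z|^{p-2}+((p+1)|s|)^{p-2}.
\]
Integrating $\mathcal B''(s)=r+(p-1)\kappa|z+s|^{p-2}$, we find
\[
|\mathcal B'(s)|\le3p\rho|s|+(p+1)^{p-2}\kappa|s|^{p-1}
\le\max\{9p^2\rho|s|,\ (3p)^p\kappa|s|^{p-1}\}.
\]
Hence \eqref{eq:bregman} holds.

The quotient $\gamma_e'(s)/s$ is nondecreasing for $s>0$. Thus $\gamma(a\delta)\le a^2\gamma(\delta)$ for $0\le a\le1$. For $\delta\in U$ and $q\in R+U^\perp$, it follows that
\[
\En(z)-\En(z+\delta)\le\ip q\delta-\gamma(\delta/2)\le4\big(\ip q{\delta/4}-\gamma(\delta/4)\big)\le4\gamma^*(q).
\]
This is \eqref{eq:reliable}. Similarly,
\[
\sum_e\mathcal B_e\big(\delta_e/(9p^2)\big)\le\gamma\big(\delta/(3p)\big)\le\gamma(\delta)/(9p^2),
\]
which gives \eqref{eq:descent}. \qed

\subsection{Some auxiliary lemmas}

We first compare the original and the scaled problems.

\begin{lemma}\label{lem:scale}
For all vectors $v$ and $y$,
\[
\gamma(\Sigma v)\le\theta k(v),\qquad
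h(y)\le\theta^{-1}\gamma^*(\theta\Sigma^{-1}y)\le h(y)+m/2 .
\]
In particular, $h(y^0)\le m$.
\end{lemma}

\begin{proof}
Let $\widetilde\gamma_e(s)=\theta k_e(s/\sigma_e)$. For $s\ge0$, its derivative is $\max\{\theta s/\sigma_e^2,\ \kappa_es^{p-1}\}$. By \eqref{eq:scale}, the nondecreasing function $\gamma_e'(s)/s$ equals $\theta/\sigma_e^2$ at $s=\sigma_e$. Hence $\widetilde\gamma_e'=\gamma_e'$ on $[\sigma_e,\infty)$, and $0\le\gamma_e'(s)\le\widetilde\gamma_e'(s)=\theta s/\sigma_e^2$ on $[0,\sigma_e]$. Therefore $\gamma_e\le\widetilde\gamma_e\le\gamma_e+\theta/2$. We sum over the edges and take conjugates.
\end{proof}

Next, we show that both marking procedures return vectors with
\begin{equation}\label{eq:output}
y'\in y^0+X^\perp,\qquad w\in X,\qquad h(y)\le m,\qquad
\|y-y'\|\le\alpha\sqrt m,\qquad\|w-\nabla h(y)\|_\infty\le\alpha .
\end{equation}
The last bound holds on every edge, and it is the reason for marking locally. In the next two lemmas, we assume that $c_{\max}/c_{\min}\le e^{O(\ell)}$ and that the randomized routines succeed. The cuts and the basis functions are then valid for all demands, so the adaptive order of the corrections is harmless.

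\begin{lemma}\label{lem:cut}
The cut-based procedure takes time $m\ell^{O(1)}$, and its output satisfies \eqref{eq:output}.
\end{lemma}

\begin{proof}
Each edge lies in at most $K$ boundaries $\partial S$. The refresh rule thus keeps $\|y-\bar y\|_\infty\le\lambda/4$. Since $h_e'$ is $1$-Lipschitz,
\begin{equation}\label{eq:lag}
\big|\eta_S-\ip{a_S}{\nabla h(y)}/\|a_S\|_1\big|\le\lambda/4 .
\end{equation}
If $S$ is marked, then $\ip{a_S}{\nabla h(y)}$ has the sign of $\eta_S$ and absolute value at least $\lambda\|a_S\|_1/2$. With $\Delta_S=\lambda/(2\|a_S\|_\infty)$, the correction lowers $h(y)$ by at least
\[
\frac\lambda2\Delta_S\|a_S\|_1-\frac12\Delta_S^2\|a_S\|^2\ \ge\ \frac\lambda4\Delta_S\|a_S\|_1\ \ge\ \frac{\lambda^2}8 .
\]
The total decrease is at most $m$. There are therefore at most $8m/\lambda^2$ corrections, and the sum of $\Delta_S\|a_S\|_1$ over all of them is at most $4m/\lambda$.

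A copy $\xi_{Se}$ is refreshed only after $\xi_S$ has moved by $\lambda/(4K|a_{Se}|)$. Summing over $S$ and $e$, we find at most
\[
\frac{4K}{\lambda}\cdot\frac{4m}{\lambda}=\frac{16Km}{\lambda^2}
\]
refreshes. To detect them, we keep for each $S$ two heaps, which hold the lower and the upper endpoints of the intervals $\xi_{Se}\pm\lambda/(4K|a_{Se}|)$. A refresh changes one entry of $\bar y$ and at most $K$ indicators. The marked sets are kept in a list. Each correction or refresh thus costs $O(K+\ell)$, and the total time is $m\ell^{O(1)}$.

At termination, \eqref{eq:lag} shows that the demand $b=C^T\nabla h(y)$ satisfies
\[
\Big|\sum_{u\in S}b_u\Big|=|\ip{a_S}{\nabla h(y)}|\le\lambda\sum_{e\in\partial S}c_e\qquad(S\in\mathcal S).
\]
By (P2), $\|f\|_\infty\le K\lambda=\alpha$. Finally, $w\in\ker C^T=X$ and $y-y^0\in\operatorname{range}C=X^\perp$.
\end{proof}

\begin{lemma}\label{lem:basis}
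The basis-based procedure takes time $m\ell^{O(1)}$, and its output satisfies \eqref{eq:output}.
\end{lemma}

\begin{proof}
Both corrections preserve the identities
\begin{equation}\label{eq:invariant}
\sum_ea_{ie}^2\xi_{ie}=\ip{a_i}{y-y^0}\qquad\text{for all } i .
\end{equation}
Consider the nonnegative energy
\[
\mathcal J=h(y)+\frac\beta2\sum_{i,e}a_{ie}^2\xi_{ie}^2,
\]
which is initially at most $m$. Each edge has at most $K$ stored numbers. A correction of the first kind therefore changes $\mathcal J$ by at most
\[
\eta_es+\frac{1+\beta K}{2}s^2=-\frac{\eta_e^2}{2(1+\beta K)}\le-\frac{\alpha^2}{8(1+\beta K)} .
\]
Since $|a_{ie_i}|\ge|a_{ie}|$, a correction of the second kind lowers $\mathcal J$ by
\[
\frac\beta2\,\frac{a_{ie}^2a_{ie_i}^2}{a_{ie}^2+a_{ie_i}^2}\,(\xi_{ie}-\xi_{ie_i})^2
\ \ge\ \frac\beta4a_{ie}^2(\xi_{ie}-\xi_{ie_i})^2\ \ge\ \frac{\alpha^2}{16\beta K^2}.
\]
Hence there are at most $16\beta K^2m/\alpha^2$ corrections, and $h(y)\le\mathcal J\le m$ throughout.

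A correction changes at most two indicators $\eta_e$ and $O(K)$ numbers $\xi_{ie}$. Some $\eta_{ie}$ exceeds $\alpha/2$ exactly when $\xi_{ie_i}$ lies outside one of the intervals $\xi_{ie}\pm\alpha/(2\beta K|a_{ie}|)$. We detect this with two heaps for each $i$. Each correction then costs $O(K\ell)$, and the total time is $m\ell^{O(1)}$.

At termination, $w\in\operatorname{range}C=X$. For every edge,
\[
|h_e'(y_e)-w_e|\le|\eta_e|+\beta\sum_i|a_{ie}|\,|\xi_{ie}-\xi_{ie_i}|\le\frac\alpha2+\frac\alpha2 .
\]
Let $b=C^T(y-y^0)$. We have $\sum_ea_{ie}^2=1$. By \eqref{eq:frame}, \eqref{eq:invariant} and Jensen's inequality,
\[
\|b\|_*^2\le\sum_i\ip{a_i}{y-y^0}^2\le\sum_{i,e}a_{ie}^2\xi_{ie}^2\le\frac{2m}\beta .
\]
Thus $\|y-y'\|^2=\|f\|^2\le4m/\beta\le\alpha^2m$. Finally, $y'-y^0\in\ker C^T=X^\perp$.
\end{proof}

The last lemma shows that $w$ is a good direction whenever the estimator has not dropped.

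\begin{lemma}\label{lem:alt}
If \eqref{eq:output} holds and $h(y')>m/4$, then $\ip{y'}{w/2}-k(w/2)\ge m/16$.
\end{lemma}

\begin{proof}
Let $v=\nabla h(y)$, so that $\ip yv=k(v)+h(y)$. Since $h\ge0$ and $\nabla h$ is $1$-Lipschitz, we have $\|v\|^2\le2h(y)\le2m$. Consequently,
\[
h(y')\le h(y)+\sqrt2\,\alpha m+\tfrac12\alpha^2m\le h(y)+2\alpha m,\qquad
\|w\|\le(\sqrt2+\alpha)\sqrt m .
\]
The Fenchel inequality gives $|y_e|\le h_e(y_e)+k_e(1)$, so $\|y\|_1\le3m/2$. Therefore
\[
\ip{y'}w=\ip yv+\ip y{w-v}+\ip{y'-y}w\ge k(v)+h(y)-3\alpha m .
\]
Every entry of $w-v$ lies in $[-1,1]$, where $k_e(s)=s^2/2$. By convexity,
\[
k(w/2)\le\tfrac12k(v)+\tfrac12k(w-v)\le\tfrac12k(v)+\tfrac14\alpha^2m .
\]
Combining these estimates, we obtain
\[
\ip{y'}{w/2}-k(w/2)\ge\tfrac12h(y')-3\alpha m\ge\frac m8-\frac m{16}. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:conv}}

We begin with the size of the auxiliary weights. Young's inequality gives $|g_ez_e|\le\kappa_e|z_e|^p/(2p)+2W^3$, and we have $\En(z^0)\le3mW^{p+1}$. Hence
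\begin{equation}\label{eq:apriori}
\En(z^0)-\En_{\min}\le5mW^{p+1},\qquad
\|z\|_\infty^p\le10pmW^{p+2}\quad\text{if }\En(z)\le\En(z^0).
\end{equation}
For such $z$, the numbers $\rho_e$, $|R_e|$ and $\gamma^*(R)$ are at most $e^{O(\ell)}$. If Step 2 is reached with $\nu\le\gamma^*(R)$, then $\varepsilon/(4m)\le\theta\le e^{O(\ell)}$. Thus $e^{-O(\ell)}\le\sigma_e\le e^{O(\ell)}$, and Lemmas~\ref{lem:cut} and~\ref{lem:basis} apply. The next two paragraphs show that the conditions $\En(z)\le\En(z^0)$ and $\nu\le\gamma^*(R)$ persist.

Let $q'=\theta\Sigma^{-1}y'$. Since $X^\perp=\Sigma U^\perp$, we have $q'\in R+U^\perp$. If $h(y')\le m/4$, then Lemma~\ref{lem:scale} gives
\[
\gamma^*(q')\le\theta\Big(\frac m4+\frac m2\Big)=\frac34\nu .
\]

Otherwise, let $\delta=\Sigma w/2\in U$. By Lemmas~\ref{lem:scale} and~\ref{lem:alt},
\[
\ip R\delta-\gamma(\delta)=\ip{q'}\delta-\gamma(\delta)\ge\theta\big(\ip{y'}{w/2}-k(w/2)\big)\ge\frac\nu{16}.
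\]
We now use \eqref{eq:descent}, \eqref{eq:reliable} and $4\nu>\varepsilon$ to obtain
\begin{equation}\label{eq:gain}
\En(z)-\En(z_{\rm new})\ge\frac{\nu}{144p^2}\ge\frac{\max\{\En(z)-\En_{\min},\ \varepsilon\}}{576p^2}.
\end{equation}
This proves \eqref{eq:contract}.

By \eqref{eq:apriori} and \eqref{eq:contract}, the error is at most $\varepsilon$ after $O(p^2\ell)$ updates of $z$. By \eqref{eq:gain}, at most $576p^2$ further updates of $z$ can occur. For each fixed $z$, there are $O(\ell)$ updates of $q$, because $\nu$ starts below $e^{O(\ell)}$ and must stay above $\varepsilon/4$. The algorithm therefore stops after $O(p^2\ell^2)$ passes, each of which takes time $m\ell^{O(1)}$. Since $p\le\ell$, a union bound shows that all randomized routines succeed with high probability. At termination, \eqref{eq:reliable} gives $\En(z)-\En_{\min}\le4\nu\le\varepsilon$. \qed

\subsection{Proof of Corollary \ref{cor:small}}

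In this proof, $\ell=p'\log(mW/\varepsilon)$, and we call a number \emph{moderate} if it is at most $\exp(\ell^{O(1)})$. Consider the dual problem
\[
\min_{y\in-g+U^\perp}\mathcal D(y),\qquad
\mathcal D(y)=\sum_e\frac{\kappa_e^{1-p'}}{p'}|y_e|^{p'}-\ip{z^0}y .
\]
It has the form \eqref{eq:problem}, with exponent $p'>2$ and data bounded by $W^{p'}$. Let $y^*$ be its minimizer, and define
\[
\mathcal Z(y)_e=\kappa_e^{1-p'}|y_e|^{p'-2}y_e .
\]
The optimality of $y^*$ means that $z^*=\mathcal Z(y^*)$ lies in $z^0+U$. Moreover, $\nabla\En(z^*)=g+y^*\in U^\perp$. Hence $z^*$ minimizes $\En$.

We apply Theorem~\ref{thm:conv} to the dual problem with a tolerance $\varepsilon'$, and call the result $y$. By \eqref{eq:apriori}, the entries of $y$ and $y^*$ are moderate. The lower bound in \eqref{eq:bregman}, applied at $y^*$, gives
\[
\sum_e\frac{\kappa_e^{1-p'}}{p'}\Big|\frac{y_e-y_e^*}2\Big|^{p'}\le\mathcal D(y)-\mathcal D(y^*)\le\varepsilon' .
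\]

It remains to restore feasibility. Fix a spanning tree. A circulation is determined by its entries off the tree, and a gradient is determined by its entries on the tree. In either case, this defines a linear projection $P$ onto $U$. It can be applied in time $O(m)$, and its norm on $\ell_\infty$ is at most $m$. We return
\[
z=z^0+P(\mathcal Z(y)-z^0).
\]
Then $z\in z^0+U$ and $z-z^*=P(\mathcal Z(y)-\mathcal Z(y^*))$. On vectors with moderate entries, $\mathcal Z$ and $\En$ have moderate Lipschitz constants. Thus $\En(z)-\En(z^*)\le M(\varepsilon')^{1/p'}$ for a moderate $M\ge1$ that does not depend on $\varepsilon'$. We take $\varepsilon'=(\varepsilon/M)^{p'}$. Then $\log(1/\varepsilon')\le\ell^{O(1)}$, and the stated running time follows. \qed

\section{Conclusions}

We have shown that weighted $p$-norm flow and voltage problems can be solved to high accuracy in nearly linear time for all $1<p<\infty$. The algorithm is driven by local residual indicators, and the energy removed by each correction pays for the work of making it. The analysis also yields a sparse factored approximate inverse for every weighted graph Laplacian.

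Some questions remain. We have assumed exact arithmetic, we have not optimized the powers of the logarithms, and we report no numerical experiments. The corrections are sequential, so a parallel version would need further ideas. Finally, the cost grows as $p$ tends to $1$ or $\infty$, so the result does not give exact maximum flows or exact transshipment in nearly linear time.

\end{document}
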